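\documentclass[11pt,twoside]{article}
\usepackage[textwidth=6in,textheight=8.2in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\var}{var}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\textbf{THE MACHTA--ZWANZIG FORMULA FOR METASTABLE LORENTZ GASES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
When the discs of a periodic Lorentz gas almost touch, the particle spends long periods in traps and only rarely passes through the narrow gates between them. In 1983, Machta and Zwanzig computed the diffusion coefficient in this regime by replacing the billiard with a Markov jump process. We prove that this replacement is asymptotically exact. For Lorentz gases close to a non-degenerate periodic disc packing, with gates of width of order $\ep$, the diffusion matrix equals that of the jump process up to a relative error $O(\ep^{1/3})$. For the triangular lattice we show that the exponent $1/3$ is sharp, and that the formula overestimates the diffusion coefficient. The proof rests on a Lasota--Yorke inequality that remains uniform as the gates close into cusps.
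\end{abstract}

\tableofcontents

\section{Introduction}
A metastable system stays for a long time in one part of its phase space before moving to another. If the motion within each part is chaotic, the system should forget how it entered before it leaves, and its transport coefficients should be those of a Markov jump process. The standard mechanical example is due to Machta and Zwanzig \cite{MZ}. Place unit discs on a triangular lattice of spacing $2+w$, and let a particle of unit speed reflect off them. For small $w$, the free region consists of triangular traps joined by gates of width $w$. Treating successive passages as independent gives the diffusion coefficient
\begin{equation}\label{eqn:MZ}
D_{\rm MZ}(w)=\frac{w(2+w)^2}{\pi\left(\sqrt3\,(2+w)^2-2\pi\right)}.
\end{equation}
This formula has been tested numerically and corrected for memory effects in \cite{KD,GS}; see also the survey \cite{Dettmann}. To our knowledge, it has not been proved that the true coefficient is asymptotic to \eqref{eqn:MZ} as $w\to0$.

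\medskip\noindent
For expanding interval maps, jump approximations are well understood. Following Keller and Liverani \cite{KL}, the limiting invariant density was found in \cite{GTHW}, and Dolgopyat and Wright \cite{DW} obtained the jump process and the diffusion coefficient. Gonz\'alez-Tokman and Peters extended these results to randomly driven maps \cite{GTP1,GTP2}, and \cite{GTP2} is our starting point. Recent related work includes \cite{MV,KB}. In \cite{DW}, interval maps are presented as the simplest setting for a method aimed at other chaotic systems, and the example named there is the billiard with narrow tunnels of \cite{MZ}.

\medskip\noindent
For each fixed small $w>0$, the Lorentz gas satisfies the Central Limit Theorem (CLT) \cite{BS,BSC,Young}. The difficulty is that the limit $w\to0$ is singular. Estimates that are uniform over families of dispersing billiards \cite{DZ,SYZ} require a lower bound on the free path; we refer to \cite{DL} for a current account of transfer operator methods. Here the limiting table has cusps, and its collision map mixes slowly \cite{Machta,CMcusp,BCD}. A typical passage through a gate involves an unbounded number of collisions as $w\to0$. Moreover, \cite{DW,GTP2} assume that the limiting holes do not return to one another. This fails for the triangular lattice, where a particle leaving a gate along its axis is reflected straight back.

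\subsection{Statement of main results}
We start from a periodic packing of discs whose complement has bounded components, called traps. We assume that the common tangent at each contact point runs transversally into a further disc on both sides. This holds whenever every trap is bounded by three discs. The discs are then perturbed so that each contact opens into a gate of width comparable to $\ep$. The precise conditions, \textbf{(I1)}--\textbf{(I3)} and \textbf{(P1)}--\textbf{(P2)}, are given in Section~\ref{sec:system}.

We study the return map $F=F^\ep$ to a fixed set $M$ of collisions that avoids the gates. It preserves the area $\mu$. For $f\ge0$, let $Z^u(f)$ be the least total variation needed to write $f\,d\mu$ as a mixture of densities on unstable curves (Definition~\ref{def:Z}). Our first result is a Lasota--Yorke inequality that survives the formation of cusps.

\begin{theorem}\label{thrm:LY}
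Assume \textbf{(I1)}--\textbf{(I3)} and \textbf{(P1)}--\textbf{(P2)}. There exist $C>0$ and $\kappa\in(0,1)$ such that for all sufficiently small $\ep>0$, all bounded measurable $f\ge0$ and all $n\ge0$,
$$Z^u(f\circ F^{-n})\le C\kappa^nZ^u(f)+C\int_Mf\,d\mu.$$
\end{theorem}

Let $Q_1,\dots,Q_m$ be the perturbed traps modulo the lattice, with total area $|Q|$. An oriented gate $e$ has width $w_e$ and leads from a trap $e_-$ to a trap $e_+$. Choose a point in each trap, periodically, and let $\Delta_e\in\mathbb R^2$ be the displacement of this point across $e$. The \emph{jump process} leaves $Q_i$ through $e$ at rate $w_e/(\pi|Q_i|)$. Its covariance per unit time is given by the usual variational formula
\begin{equation}\label{eqn:SJ}
v\cdot\Sigma_J^\ep v=\frac1{\pi|Q|}\min_{\chi\in\mathbb R^m}\sum_ew_e\big(v\cdot\Delta_e+\chi(e_+)-\chi(e_-)\big)^2,
\end{equation}
where the sum is over oriented gates modulo the lattice. Let $\Sigma^\ep$ be the covariance matrix in the CLT for the position of the billiard particle.

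\begin{theorem}\label{thrm:main}
In the setting of Theorem~\ref{thrm:LY}, there exists $C>0$ such that for all sufficiently small $\ep>0$, as quadratic forms,
$$(1-C\ep^{1/3})\,\Sigma_J^\ep\le\Sigma^\ep\le(1+C\ep^{1/3})\,\Sigma_J^\ep .$$
\end{theorem}

No condition on the return of holes is needed. For the triangular lattice, symmetry gives $\Sigma=2D(w)\,\mathrm{Id}$, and the immediate return along the axis determines the order and sign of the error.

\begin{theorem}\label{thrm:MZ}
For unit discs on the triangular lattice of spacing $2+w$, there exist $C>c>0$ such that for all sufficiently small $w>0$,
$$1-Cw^{1/3}\le\frac{D(w)}{D_{\rm MZ}(w)}\le1-cw^{1/3}.$$
\end{theorem}

Several ingredients have precedents. Theorem~\ref{thrm:LY} plays the role of the growth lemma for standard pairs \cite{CD,CM}. We prove it with densities of bounded variation, in the manner of Rychlik \cite{Rychlik}, and with the usual linear bound on complexity for billiards. The adiabatic invariant in Lemma~\ref{lem:tunnel} extends the one known for cusps \cite{Machta,CMcusp}. Section~\ref{sec:jump} approximates the dynamics by a Markov chain, as Markov sieves do \cite{BSC}. Our justification of this approximation is a compensated compactness estimate \cite{Murat}, proved by a decomposition into frequency cones as in \cite{BT}. It uses no stable manifolds, and it requires only ergodicity of the limiting billiard. We treat periodic arrays of discs, and do not address random environments.

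Section~\ref{sec:prelim} collects facts about wave fronts. In Section~\ref{sec:system} we introduce the system and analyse the motion near a gate. Theorem~\ref{thrm:LY} is proved in Section~\ref{sec:LY}. In Section~\ref{sec:jump} we derive the master equation for the masses of the traps. Theorems~\ref{thrm:main} and~\ref{thrm:MZ} are proved in Sections~\ref{sec:var} and~\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}
\begin{notation}
We write $A\lesssim B$ or $A=O(B)$ for a bound whose constant is independent of $\ep$ and of the curves, trajectories and auxiliary parameters involved. We write $A\asymp B$ if $A\lesssim B\lesssim A$. Further dependence of a constant is shown by subscripts. Throughout, $\ep$ is sufficiently small.
\end{notation}

A collision with a disc of radius $r$ is described by the polar angle $\psi$ of the impact point and the angle $\varphi$ from the outward normal to the outgoing velocity. We put $s=\cos\varphi$ and $L=r\sin\varphi$. The collision map preserves $d\mu=d\psi\,dL$. This is the usual measure on oriented lines, so the lines crossing a segment of length $w$ from a given side have measure $2w$. Time reversal is $\iota(\psi,L)=(\psi,-L)$. The rays tangent to another given disc form two decreasing curves in the $(\psi,\varphi)$ plane, and the rays meeting that disc lie between them \cite{CM}.

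\begin{definition}
A \emph{front} is a $C^2$ family of rays parametrised by their direction $\theta$. Let $v=(\cos\theta,\sin\theta)$, let $z(\theta)$ be the point where the supporting line touches the envelope of the family, and define $u$ by $dz=-uv\,d\theta$. A point $q=z+Rv$ on the ray satisfies
\begin{equation}\label{eqn:dq}
dq=(dR-u\,d\theta)\,v+Rv^\perp d\theta .
\end{equation}
The front is \emph{dispersing} if $R>0$ along its rays.
\end{definition}

During a free flight, $\theta$ and $u$ are constant and $R$ grows by the length of the flight. At a collision, with $\mp$ denoting values before and after it, the mirror equation \cite[Chapter 3]{CM} gives
\begin{equation}\label{eqn:mirror}
\frac1{R^+}=\frac1{R^-}+\frac2{rs},\qquad
\Lambda:=\left|\frac{d\theta^+}{d\theta^-}\right|=\frac{R^-}{R^+}=1+\frac{2R^-}{rs}.
\end{equation}
Since $\theta^+=\psi+\varphi$, we also have
\begin{equation}\label{eqn:slope}
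d\psi=\frac a2\,d\theta^+,\qquad d\varphi=\Big(1-\frac a2\Big)d\theta^+,\qquad\text{where }a:=1-\frac1\Lambda=\frac{2R^+}{rs}.
\end{equation}
Thus a dispersing front traces an increasing curve at each collision. The next estimates do not involve the lengths of the flights or their number.

\begin{lemma}\label{lem:front}
Let $B$ be at least twice the largest radius. Suppose that a front starts with $|u|\le B$ and $R\ge R_0>0$, and that all its rays hit the same sequence of $n$ discs non-tangentially. Let $\theta_j$ be the direction after the $j^{\rm th}$ collision, $g=|d\theta_0/d\theta_n|$ and $s_{\min}=\min_{1\le j\le n}s_j$. Then, with constants depending only on $B$, $R_0$ and the radii, and with $'=d/d\theta_0$:
\begin{itemize}
\item[(a)] $|u|\le B$ after every collision;
\item[(b)] $g\lesssim s_{\min}$, $\ g|s_j'|\le1$ and $|g'|\lesssim1/s_{\min}$;
\item[(c)] for each $j$ and $t>0$, the set $\{\theta_0:s_j<t\}$ has length $O(t^2)$.
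\end{itemize}
\end{lemma}
\begin{proof}
Put $\lambda_j=|\theta_j'|$, $d_j=\lambda_j-\lambda_{j-1}=a_j\lambda_j$ and
$$p_j=R_j^-\lambda_{j-1}=R_j^+\lambda_j=\tfrac12r_js_jd_j.$$
The widths $p_j$ increase with $j$ and are at least $R_0$. Hence $\lambda_n\ge d_j\gtrsim1/s_j$. By \eqref{eqn:slope}, $|s_j'|\le\lambda_j$ and $p_j=r_js_j|\psi_j'|\le r_js_j|\varphi_j'|$. As $\varphi_j$ is monotone, this proves (c) and the first two bounds in (b).

At a collision, $v^-\cdot dq=v^+\cdot dq$ and $|dq|=\frac12ra|d\theta^+|$. Differentiating \eqref{eqn:mirror} gives $dR^+=\Lambda^{-2}dR^-+\frac12ra^2ds$. By \eqref{eqn:dq},
$$u^+d\theta^+=\Lambda^{-2}u^-d\theta^--(1-\Lambda^{-2})\,v^+\!\cdot dq+\tfrac12ra^2ds,$$
so $|u^+|\le\Lambda^{-3}|u^-|+2ra^2$. Since $\Lambda^{-3}\le1-a$, this proves (a). It also gives
\begin{equation}\label{eqn:u}
|u_i|\lambda_i^3\le B+B\sum_{j\le i}d_j^2\lambda_j .
\end{equation}
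From $d\log\Lambda=a(dR^-/R^--ds/s)$ and \eqref{eqn:dq},
$$|(\log\Lambda_i)'|\le\frac{2d_i}{s_i}+\frac{|u_{i-1}|\lambda_{i-1}^3}{p_i}\Big(\frac1{\lambda_{i-1}}-\frac1{\lambda_i}\Big).$$
Insert \eqref{eqn:u} and use $\sum_{i>j}p_i^{-1}(\lambda_{i-1}^{-1}-\lambda_i^{-1})\le(p_j\lambda_j)^{-1}$. We obtain
$$|(\log\lambda_n)'|\lesssim1+\sum_j\frac{d_j}{s_j}+\sum_j\frac{d_j^2}{p_j}\lesssim1+\sum_j\frac{d_j}{s_j}\lesssim\frac{\lambda_n}{s_{\min}}.$$
Dividing by $\lambda_n$ proves the last bound in (b).
\end{proof}

The following classical facts will be used only at fixed $\ep>0$.

\begin{theorem}[\cite{BS,BSC,Young,CM,MT}]\label{thrm:classical}
Consider a periodic Lorentz gas with disjoint discs and finite horizon. Modulo the lattice, its collision map is ergodic. For absolutely continuous initial distributions, the position $q(t)$ satisfies the functional CLT with a covariance matrix $\Sigma$. The same holds for the collision points $q_n$, with $\Sigma$ multiplied by the mean free path. Moreover, $\|\max_{k\le n}|q_k-q_0|\|_{L^p(\mu)}\le C_p\sqrt n$ for every $p<\infty$.
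\end{theorem}

\section{Metastable billiards and their perturbations}\label{sec:system}
\subsection{The initial system}
We fix a collection of closed discs with disjoint interiors that satisfies the following conditions.
\begin{itemize}
\item[\textbf{(I1)}] Periodic packing with bounded traps.\\
The collection is invariant under a lattice and finite modulo that lattice. The components of its complement, the \emph{traps}, are bounded.
\item[\textbf{(I2)}] Transversal axes.\\
Starting from any contact point and following the common tangent in either direction, the first disc encountered is met transversally.
\item[\textbf{(I3)}] Ergodic traps.\\
The collision map of each trap is ergodic.
\end{itemize}

\begin{remark}\label{rem:assumptions}
Condition \textbf{(I3)} holds by the ergodicity of dispersing billiards with cusps \cite{Rehacek}; see also \cite{CMcusp}. We list it because it is the only statistical property of the initial system that we use. If a trap is bounded by three discs, the common tangent of two of them can leave it only by entering the third, so \textbf{(I2)} holds. It fails for the square lattice, where opening the gates creates an infinite horizon.
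\end{remark}

\subsection{The perturbations}
\begin{itemize}
\item[\textbf{(P1)}] Small periodic perturbations.\\
For $\ep>0$ the discs are disjoint and periodic. As $\ep\to0$, the lattice and the centres and radii of a set of representatives converge to those of the initial system.
\item[\textbf{(P2)}] Width of gates.\\
If two discs touch when $\ep=0$, the shortest segment joining them, called a \emph{gate}, has length $w\asymp\ep$.
\end{itemize}
The gates divide the free region into the perturbed traps. The graph of traps and gates is connected, because the free region is. The \emph{axis} of a gate is its perpendicular bisector, and $\bar e$ denotes the reverse of the oriented gate $e$. The horizon is bounded uniformly in $\ep$. Indeed, a limit of free segments either lies in the closure of one trap or runs through a contact point along the common tangent.

\subsection{The motion near a gate}
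Keep only the two discs next to a gate of width $w$. Use coordinates $(x,y)$ centred at the midpoint of the gate, with its axis as the $x$-axis. Consider a complete trajectory of this two-disc billiard, with collisions at $q_1,\dots,q_N$, where $1\le N<\infty$. Let $x_n$ be the abscissa of $q_n$, let $\tau_n=|q_{n+1}-q_n|$, and let $\ell_n$ be the length of a tangent from $q_n$ to the opposite disc. Then $\ell_n\asymp|q_n|+\sqrt w$. Put $\sigma=\ell_1$, and call a collision \emph{inner} if $1<n<N$.

\begin{lemma}\label{lem:tunnel}
If $\min_n\ell_n$ is smaller than a suitable constant, then:
\begin{itemize}
\item[(a)] $\ell_n\lesssim\sigma$ and $\sigma^3\lesssim\ell_n^2$ for all $n$, while $\ell_n^2s_n\asymp\sigma^3$ and $s_n\gtrsim\sigma$ for inner $n$;
\item[(b)] $\ell_N\asymp\sigma$ and $s_1,s_N\lesssim\sigma$, and if $N\ge2$ then $s_{N-1}\lesssim\sigma\asymp\tau_{N-1}$;
\item[(c)] the incoming and outgoing lines make an angle $O(\sigma)$ with the axis and pass within $O(\sigma^2)$ of the origin;
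\item[(d)] the gate is crossed at most once; if it is crossed then $\sigma^3\lesssim w$, and otherwise $\sigma^3\gtrsim w$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\tau_n\le\min(\ell_n,\ell_{n+1})$, we have $\ell_n\asymp\ell_{n+1}$. We first work with a maximal run of consecutive collisions in a fixed small neighbourhood of the gate, containing the index that minimises $\ell_n$.

Seen from $q_n$, the opposite disc, of radius $r$, fills a cone of half-angle $\pi/2-\arctan(\ell_n/r)$. The axis of this cone makes an angle $O(\ell_n)$ with the normal at $q_n$. The two rays of the trajectory at $q_n$ both lie in the cone exactly when $n$ is inner. Hence
\begin{equation}\label{eqn:visible}
s_n\gtrsim\ell_n\quad\text{for inner }n,\qquad s_n\lesssim\ell_n\quad\text{for }n=1,N.
\end{equation}
Let $\beta_n\asymp x_n$ be the signed angular position of $q_n$ on its disc, measured from the gate. Let $\gamma_n\in(0,\pi)$ be the angle between the velocity and the rightward tangent at $q_n$, so that $s_n=\sin\gamma_n$. Let $\alpha_n\in(0,\pi)$ be the unsigned angle between $q_{n+1}-q_n$ and the positive $x$-direction. Then
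\begin{equation}\label{eqn:angles}
\alpha_n=\gamma_n-\beta_n=\gamma_{n+1}+\beta_{n+1},\qquad x_{n+1}-x_n=\tau_n\cos\alpha_n.
\end{equation}
In particular $|s_{n+1}-s_n|\lesssim\ell_n$, and $s_n\asymp s_{n+1}$ when both collisions are inner.

Call an inner collision \emph{outward} if $x_n\cos\alpha_{n-1}\ge0$. Suppose, by symmetry, that $x_n\ge0$ and $\alpha_{n-1}\le\pi/2$. Then \eqref{eqn:angles} gives $\alpha_{n-1}\ge\gamma_n\ge\alpha_n$ and $x_{n+1}\ge x_n$. So all later inner collisions of the run are outward, with $|x_n|$ increasing and $s_n$ decreasing. If $k$ is the last of them, the sum of $|x_{n+1}-x_n|/s_n$ within this block is at most $|x_k|/s_k\lesssim1$. The time-reversed statement holds for \emph{inward} collisions, those with $x_n\cos\alpha_n\le0$. An inner collision following one that is not inward is outward, so the two blocks miss at most one inner collision. Each single term is bounded by $\ell_n/s_n\lesssim1$. Thus, summing over consecutive inner collisions of the run,
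\begin{equation}\label{eqn:sum}
\sum_n\frac{|x_{n+1}-x_n|}{s_n}\lesssim1.
\end{equation}

The power of $q_n$ with respect to the opposite disc is
\begin{equation}\label{eqn:power}
\ell_n^2=\tau_n(\tau_n+2rs_{n+1})=\tau_{n-1}(\tau_{n-1}+2rs_{n-1}).
\end{equation}
Put $J_n=\tau_ns_ns_{n+1}$. If $n$ and $n+1$ are inner, then $J_n\asymp\ell_n^2s_n\asymp\ell_{n+1}^2s_{n+1}$, by \eqref{eqn:visible} and \eqref{eqn:power}. Moreover
$$\frac{J_n}{J_{n-1}}=1+\frac{\tau_{n-1}^2-\tau_n^2}{2r\tau_{n-1}s_{n-1}}\le1+\frac{|\tau_n-\tau_{n-1}|}{rs_{n-1}},$$
and the reciprocal obeys the same bound with $s_{n+1}$ in place of $s_{n-1}$. Since $|\tau_n-\tau_{n-1}|\le|q_{n+1}-q_{n-1}|\lesssim|x_{n+1}-x_{n-1}|$, \eqref{eqn:sum} shows that the numbers $\ell_n^2s_n$ are mutually comparable over the inner collisions of the run.

With \eqref{eqn:visible} and $\ell_n\asymp\ell_{n+1}$, this gives $\ell_n^3\lesssim\min_k\ell_k^2$ throughout the run. If the minimum is small enough, the run therefore contains every collision. When $N\ge3$ we have $s_2\asymp\ell_2\asymp\ell_1$ and $s_{N-1}\asymp\ell_{N-1}\asymp\ell_N$. Parts (a) and (b) follow, using \eqref{eqn:power} for $\tau_{N-1}$; for $N\le2$ they follow directly from \eqref{eqn:visible} and \eqref{eqn:power}. Part (c) follows from (b), since $q_1$ and $q_N$ have ordinates $O(\sigma^2)$.

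A collision changes the horizontal velocity by $O(|x_n|)$, in the direction away from the gate. Hence there is at most one crossing. A collision adjacent to the crossing is visible from the gate, so it has $\ell_n\lesssim\sqrt w$, and $\sigma^3\lesssim w$. If there is no crossing, the horizontal velocity changes sign at some collision. There $s_n\asymp1$, so the collision is inner and $\sigma^3\asymp\ell_n^2\gtrsim w$.
\end{proof}

A line that passes through the gate without any collision has angle $O(\sqrt w)$ and passes within $w$ of the origin. For such a line we put $\sigma=\sqrt w$.

\subsection{The return map}
Fix a small $\delta>0$. Let $M$ be the set of collisions, modulo the lattice, for which $\psi$ is at distance at least $\delta$ from the contact points of the initial disc and $|L|\le(1-\delta)r^0$, where $r^0$ is the initial radius. This is a finite union of rectangles, independent of $\ep$. We regard them as lying apart from each other in one plane, with the maximum norm. Let $M_i$ be the part of $M$ on $\partial Q_i$.

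Let $F=F^\ep$ be the first return map to $M$. It is defined almost everywhere, preserves $\mu$ and satisfies $\iota F\iota=F^{-1}$. Let $o_e$ be the collision in the trap $e_-$ that sends the particle along the axis into the gate $e$. By \textbf{(I2)}, it stays in a compact part of the interior of $M$. The \emph{hole} $H_e\subset M$ is the set of points that cross $e$ before returning, and $H=\bigcup_eH_e$.

\begin{lemma}\label{lem:return}
If $\delta$ is small enough, there exists $\eta_0>0$ such that the following hold wherever $F$ is defined.
\begin{itemize}
\item[(a)] From a point within $\eta\le\eta_0$ of $o_e$, the particle makes all the collisions of a two-disc trajectory at $e$, with $\sigma\lesssim\sqrt\eta+\sqrt\ep$, and its next collision is in the interior of $M$. The intermediate collisions are at distance at least $\delta/2$ from $M$.
\item[(b)] Given $\eta>0$, for small $\ep$, points at distance at least $\eta$ from all $o_e$ return after at most $C_\eta$ collisions and cross no gate.
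\item[(c)] $F^\ep\to F^0$ almost everywhere.
\item[(d)] $\mu(H_e)=2w_e$ and $FH_e=\iota H_{\bar e}$. The rays of $H_e$ make an angle $O(\ep^{1/3})$ with the axis, and their lines pass within $O(\ep^{2/3})$ of the midpoint of the gate. For some $c>0$, $H_e$ contains the $c\ep^{2/3}$-neighbourhood of $o_e$.
\end{itemize}
\end{lemma}
\begin{proof}
A line that is $O(\eta)$-close to the axis can meet the two discs only where $|x|\lesssim\sqrt\eta$. So (a) follows from Lemma~\ref{lem:tunnel} and \textbf{(I2)}.

Suppose a trajectory comes within a small distance $d$ of a gate. The corresponding two-disc trajectory has either no collision or one with $\ell_n\lesssim d+\sqrt\ep$. By Lemma~\ref{lem:tunnel}, $\sigma\to0$ as $d,\ep\to0$. Thus the trajectory came from a collision near some $o_e$, and it hits $M$ at the latest on leaving the two discs. Fix $d_0$ for which this conclusion holds for all small $\delta$ and $\ep$.

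Until a trajectory from $M$ returns or comes within $d_0$ of a gate, its flights have length $\gtrsim d_0^2$ and each collision deflects it by $O(\sqrt\delta)$. For small $\delta$ this phase has bounded duration. Otherwise, letting $\delta,\ep\to0$, we would find a straight segment in the closure of a trap that is longer than its diameter. The remaining collisions before the return belong to one two-disc trajectory. If the starting point is $\eta$-far from every $o_e$, the previous paragraph shows that this trajectory stays at a distance $d(\eta)>0$ from the gate. Then $\gamma_n$ changes monotonically in steps $\gtrsim d(\eta)$, by \eqref{eqn:angles}. This proves (b).

Almost every return of the initial system involves finitely many collisions, no tangency and no point of $\partial M$. Such a return is stable under perturbation, which proves (c).

By (a), (b) and Lemma~\ref{lem:tunnel}(d), there is at most one crossing between two returns. Almost every trajectory visits $M$ in the past and the future, by ergodicity. Hence the flow identifies $H_e$ with the lines crossing $e$, and $\mu(H_e)=2w_e$. Time reversal gives $FH_e=\iota H_{\bar e}$. The remaining claims follow from (a) and Lemma~\ref{lem:tunnel}(c),(d).
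\end{proof}

\section{The uniform Lasota--Yorke inequality}\label{sec:LY}
In this section we prove Theorem~\ref{thrm:LY}. Flights ending in $M$ have length bounded below. So there exists $a_*>0$ such that any dispersing front has $a\ge a_*$ at a collision in $M$.

\begin{definition}\label{def:Z}
An \emph{unstable curve} is a curve $W\subset M$ whose outgoing rays form a front with $a=2R^+/(rs)\in[a_*,1]$ and $|u|\le B$. Its image under $\iota$ is a \emph{stable curve}. A density $\rho\ge0$ on $W$ is taken with respect to $d\theta$, and $\var\rho$ is the variation of its extension by zero. For $f\ge0$ on $M$, let
$$Z^u(f)=\inf\int\var\rho_\alpha\,d\alpha,\qquad Z^s(f)=Z^u(f\circ\iota),$$
where the infimum is over representations of $f\,d\mu$ as a measurable mixture of densities $\rho_\alpha$ on unstable curves $W_\alpha$.
\end{definition}

By \eqref{eqn:dq} and \eqref{eqn:slope}, unstable curves have bounded curvature and positive slopes bounded away from $0$ and $\infty$. We take $a_*$ small and $B$ large, so that straight segments of some fixed slope are unstable curves. The functionals $Z^u$ and $Z^s$ are subadditive and homogeneous.

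A \emph{piece} of $W$ is a maximal open arc whose points hit the same discs up to their return, with no tangency and no visit to $\partial M$. By Lemma~\ref{lem:front}(a), $F$ maps each piece to an unstable curve. It transforms a density $\rho$ into $\rho g$, where $g\le1-a_*$ is as in Lemma~\ref{lem:front}. In a mixture representing $f\,d\mu$, the pieces carry all the mass. For $G\ge0$ on $W$, put $V(G)=\sum_I\var(G\one_I)$, the sum being over pieces. Since $\sup\rho\le\frac12\var\rho$ and $\sup G\le\frac12V(G)$,
\begin{equation}\label{eqn:product}
V(\rho G)\le V(G)\var\rho .
\end{equation}
For $0<t\le1$, let $\chi_t$ be the function of $s_{\min}$ that equals $1$ on $[0,t]$, equals $0$ on $[2t,\infty)$, and is linear in between.

\begin{lemma}\label{lem:onestep}
Let $W$ be an unstable curve and let $\ep\le\eta\le\eta_0$.
\begin{itemize}
\item[(a)] If $W$ lies within $\eta$ of $o_e$, its pieces with at least one collision at the two discs of $e$ satisfy
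$$\sum_I\Big(\sup_Ig+\int_I\frac{d\theta}{s_{\min}}\Big)\lesssim\sqrt\eta.$$
\item[(b)] In general, $V(g\chi_t)\lesssim\sqrt\eta+C_\eta t$ if $\ep$ is small in terms of $\eta$. In particular, $V(g)+V(g\chi_t)\lesssim1$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Cut $W$ into a bounded number of arcs $W'$ on which the first collision is smooth. By Lemma~\ref{lem:front}(c), $\int_{W'}d\theta/s_1\lesssim\sqrt\eta$. On any single piece, with $N$ collisions at the two discs, $s_{\min}\gtrsim\min(s_1,s_N)$ and $g\lesssim s_1\lesssim\sqrt\eta$. So each single piece contributes $O(\sqrt\eta)$, again by Lemma~\ref{lem:front}(c). In each $W'$, at most two pieces have $N=1$, and at most two reach an end of $W'$. It suffices to show that every other piece $I$ satisfies
\begin{equation}\label{eqn:complete}
\sup_Ig+\int_I\frac{d\theta}{s_N}\lesssim\int_I\frac{d\theta}{s_1}.
\end{equation}

Inner collisions are never tangential. So at each end of $I$, either $s_N\to0$ or the outgoing ray becomes tangent to the opposite disc. The angle $\varphi_N$ has constant sign on $I$, since $s_N$ is small, and the last collision traces an increasing curve. Each alternative therefore occurs at no more than one end, and hence at exactly one.

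Let $\sigma_I$ be the value of $\ell_N$ at the end of the second kind. There $s_N\asymp\sigma_I$, since both bounds in \eqref{eqn:visible} apply in the limit. As we move to the other end, $s_N$ decreases to $0$. By \eqref{eqn:slope}, $q_N$ moves by $O(\sigma_I)$ in the direction of the tangential velocity. If this direction is away from the gate, $\ell_N$ increases. Otherwise the outgoing rays cross the gate and $\sigma_I\asymp\sqrt w$. In both cases $\sigma\asymp\ell_N\asymp\sigma_I$ on all of $I$.

We have $\tau_{N-1}\le R_N^-\le\tau_{N-1}+r_{N-1}s_{N-1}/2$. So Lemma~\ref{lem:tunnel}(b) gives $R_N^-\asymp\sigma_I$ and $\Lambda_N\asymp\sigma_I/s_N$. With $\hat g=|d\theta_0/d\theta_{N-1}|\ge g$, it follows that
$$|d\theta_0|\asymp\hat g\,\frac{s_N}{\sigma_I}\,|ds_N|.$$
Integration yields $\int_Id\theta/s_N\lesssim\sup_I\hat g$ and $\inf_I\hat g\lesssim\int_Id\theta/\sigma_I\lesssim\int_Id\theta/s_1$. Lemma~\ref{lem:front}(b), applied to the first $N-1$ collisions, bounds the oscillation of $\hat g$ by a multiple of $\int_Id\theta/s_1$. This proves \eqref{eqn:complete}.

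(b) By Lemma~\ref{lem:front}(b), on any piece,
$$\var(g\chi_t\one_I)\lesssim\sup_I(g\chi_t)+\int_{I\cap\{s_{\min}\le2t\}}\frac{d\theta}{s_{\min}}.$$
Cut $W$ at the boundaries of the $\eta$-neighbourhoods of the points $o_e$, which can only increase $V$. The pieces covered by (a) contribute $O(\sqrt\eta)$. The others involve at most $C_\eta$ collisions. Each collision cuts a front into a bounded number of parts, so their number is also bounded in terms of $\eta$. Each contributes at most $C_\eta t$, by Lemma~\ref{lem:front}(b),(c). For the last claim take $\eta=\eta_0$ and note that $\chi_1=1$.
\end{proof}

We define pieces for $F^n$ in the same way. A point is \emph{$(n,t)$-regular} if $s>t$ at all its collisions up to the $n^{\rm th}$ return.

\begin{lemma}\label{lem:complexity}
There is a constant $C$, independent of $n$ and $t$, with the following property. Given $n$ and $t$, there exists $l>0$ such that, for small $\ep$, the $(n,t)$-regular points of an unstable curve of length at most $l$ lie in at most $Cn$ pieces for $F^n$. These points make at most $C_tn$ collisions up to the $n^{\rm th}$ return.
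\end{lemma}
\begin{proof}
Within $\eta\ll t^2$ of $o_e$, any first collision at the two discs has $s_1<t$. Thus the last claim follows from Lemma~\ref{lem:return}.

Consider a thin dispersing front whose two extreme rays next hit discs with $s>t$. Prolong the shorter flight by a small multiple of $t$. Its endpoint is at depth $\gtrsim t^2$ in a disc, so the corresponding point of the other ray lies in that disc too. That point is at most a small multiple of $t$ beyond the collision of its own ray, so both rays hit the same disc. No other disc fits between them. Hence the whole front hits this disc, with $s>t$ by monotonicity of $\varphi$, and it expands by at most $C_t$. By induction, if $l$ is small, the arc between two regular points has one itinerary, with no tangencies, until one of them completes its $n^{\rm th}$ return.

For each $j$, let $I_j$ be the smallest arc containing the regular points that make at least $j$ collisions up to their $n^{\rm th}$ return. At the $j^{\rm th}$ collision, $I_j$ becomes a very short increasing curve, which crosses $\partial M$ at most twice. A regular point with the largest number of collisions belongs to every non-empty $I_j$. By Lemma~\ref{lem:return} with $\eta=\eta_0$, only $O(n)$ of its collisions are within $\delta/2$ of $M$. So there are $O(n)$ crossings of $\partial M$ in all. Regular points not separated by one of them lie in the same piece.
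\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:LY}]
Write $g=g(1-\chi_t)+g\chi_t$ and expand the weight $\prod_{k<n}g\circ F^k$ into $2^n$ terms. Let $G$ be the term with no factor $g\chi_t$. By \eqref{eqn:product} and Lemma~\ref{lem:onestep}(b), the other terms send a density $\rho$ to densities of total variation at most
$$C^n(\sqrt\eta+C_\eta t)\var\rho.$$
The function $G$ is bounded by $(1-a_*)^n$ and vanishes off the $(n,t)$-regular points. On each piece it has Lipschitz constant at most $C_{n,t}$. By Lemma~\ref{lem:complexity}, its variation on an arc of length at most $l$, counting a jump to zero at each end of each piece, is at most
$$\omega:=Cn(1-a_*)^n+C_{n,t}\,l.$$
Divide the parameter line into intervals $J$ of length $l$. Then $\sum_J\sup_J\rho\le\var\rho+\|\rho\|_1/l$, and therefore
$$\sum_I\var(\rho G\one_I)\le\big((1-a_*)^n+\omega\big)\var\rho+\omega\|\rho\|_1/l.$$
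Choose $n$ large, and then $\eta$, $t$ and $l$ small, in this order. For small $\ep$, the image of $\rho$ under $F^n$ has total variation at most $\frac12\var\rho+C\|\rho\|_1$. A single step multiplies the variation by a bounded factor, by \eqref{eqn:product}. Mass is conserved, so the result follows by iterating and integrating over the mixture.
\end{proof}

By time reversal, the same inequality holds for $Z^s(f\circ F^n)$.

\begin{corollary}\label{cor:holes}
We have $Z^s(\one_{H_e})+Z^u(\one_{FH_e})\lesssim1$. Moreover, $H$ is contained in a set $\hat H$ with $\mu(\hat H)\lesssim\ep$ and $Z^s(\one_{\hat H})=Z^u(\one_{\iota\hat H})\lesssim\ep^{2/3}$.
\end{corollary}
\begin{proof}
Foliate $M$ by straight unstable segments, apply $F$, and keep the pieces that cross $e$. This gives $Z^u(\one_{FH_e})\lesssim1$, and time reversal gives the bound for $H_e$.

Near $o_e$, describe a ray by its angle $\theta$ with the axis and its signed distance $y$ from the midpoint of the gate, so that $d\mu=d\theta\,dy$. Let $\hat H$ be the union of the boxes $|\theta|\le C\ep^{1/3}$, $|y|\le C\ep^{2/3}$ given by Lemma~\ref{lem:return}(d). For fixed $y$, the reversed rays form a front whose envelope is a circle of radius $|y|$ about the midpoint. They arrive at $M$ with $R\asymp1$ and $|u|=|y|$. After reflection they form an unstable curve, carrying a density of variation $O(1)$ by Lemma~\ref{lem:front}. Integrate over $y$.
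\end{proof}

\section{The jump process}\label{sec:jump}
In this section we show that densities reach equilibrium within each trap, and that the masses of the traps then follow a master equation. Write $\ip fh=\int_Mfh\,d\mu$ and $Uh=h\circ F$. To avoid questions of periodicity we use the lazy operator
$$P=\tfrac12(\mathrm{Id}+U).$$
After increasing $\kappa$, the inequality of Theorem~\ref{thrm:LY} holds for $Z^s(P^nh)$ and $Z^u(P^{*n}f)$. Let $\Pi$ be the orthogonal projection onto the functions constant on each $M_i$, and $\Pi_0$ the projection onto the constants. For signed $f$, put
$$\|f\|_u=\inf\big\{Z^u(f_1)+Z^u(f_2)+\|f_1\|_\infty+\|f_2\|_\infty:\ f=f_1-f_2,\ f_1,f_2\ge0\big\},$$
and define $\|\cdot\|_s$ similarly. Functions are extended by zero outside $M$.

\subsection{A Markov approximation}
The transversality of stable and unstable curves enters through the following lemma.

\begin{lemma}\label{lem:pairing}
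For bounded $f,h$, let $\mathcal C(y)=\int f(x)h(x+y)\,dx$.
\begin{itemize}
\item[(a)] If $f,h\ge0$, then $\ip fh\lesssim Z^u(f)Z^s(h)$.
\item[(b)] $|\mathcal C(y)-\mathcal C(0)|\lesssim|y|^{1/2}\|f\|_u\|h\|_s$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take densities $\rho$ and $\tilde\rho$ on an unstable curve $W$ and a stable curve $\tilde W$. The map $(x,\tilde x)\mapsto\tilde x-x$ is injective on $W\times\tilde W$, with Jacobian bounded below. It sends the product measure to one with density $O(\var\rho\,\var\tilde\rho)$. Integrating over the two mixtures bounds $\mathcal C$ almost everywhere, and $\mathcal C$ is continuous.

(b) We may assume $f,h\ge0$. Cover the non-zero frequencies by two symmetric open cones. Choose the first so that its directions are uniformly non-orthogonal to all unstable tangents, and the second likewise for stable tangents. Split a radial Littlewood--Paley kernel accordingly, as $\Phi=\Phi^u+\Phi^s$, and write $\Phi_k=4^k\Phi(2^k\cdot)$. For each unit unstable tangent $\mathbf t$ we have $\Phi^u=\mathbf t\cdot\nabla\Psi^{\mathbf t}$, where $\Psi^{\mathbf t}$ is a Schwartz function depending smoothly on $\mathbf t$. Along an unstable curve $c(l)$ of unit speed, with $\mathbf t=c'$,
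$$2^k\Phi_k^u(x-c(l))=-\frac d{dl}\Big[\Psi_k^{\mathbf t(l)}(x-c(l))\Big]+\mathbf t'(l)\cdot(\partial_{\mathbf t}\Psi^{\mathbf t})_k(x-c(l)).$$
Integrate by parts against a density. The curvature is bounded and $d\theta/dl$ is Lipschitz, so we obtain $\|\Phi_k^u*f\|_1\lesssim2^{-k}Z^u(f)$. Similarly $\|\Phi_k^s*h\|_1\lesssim2^{-k}Z^s(h)$. Hence
$$\|\Phi_k*\mathcal C\|_\infty\lesssim2^{-k}\big(Z^u(f)\|h\|_\infty+\|f\|_\infty Z^s(h)\big).$$
The Littlewood--Paley characterisation of H\"older functions gives (b).
\end{proof}

Let $S_\zeta$ be convolution with a smooth, even, compactly supported probability density at a small scale $\zeta$, followed by restriction to $M$. It is self-adjoint and contracts every $L^p$ norm. It changes $\one_{M_i}$ only on a set of measure $O(\zeta)$. For $f\ge0$, foliating by straight segments gives $Z^u(S_\zeta f)+Z^s(S_\zeta f)\lesssim\zeta^{-1}\|f\|_1$. So, with $n_\zeta=\lceil\log\zeta/\log\kappa\rceil$,
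\begin{equation}\label{eqn:recover}
Z^u(P^{*k}S_\zeta f)+Z^s(P^kS_\zeta f)\lesssim\|f\|_1\qquad(k\ge n_\zeta).
\end{equation}
Put $A_{\zeta,k}=S_\zeta P^kS_\zeta$.

\begin{lemma}\label{lem:markov}
If $k_1,\dots,k_j\ge n_\zeta$ and $k=k_1+\dots+k_j$, then
$$\big|\ip f{P^kh}-\ip f{A_{\zeta,k_1}\cdots A_{\zeta,k_j}h}\big|\lesssim j\,\zeta^{1/2}\|f\|_u\|h\|_s .$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pairing}(b), inserting $S_\zeta$ or $S_\zeta^2$ into a pairing $\ip{\tilde f}{\tilde h}$ changes it by $O(\zeta^{1/2}\|\tilde f\|_u\|\tilde h\|_s)$. The intermediate restriction to $M$ in $S_\zeta^2$ affects only a set of measure $O(\zeta)$. Make the insertions from right to left. At each stage $\tilde f$ is an iterate of $f$ under $P^*$, so $\|\tilde f\|_u\lesssim\|f\|_u$. The function $\tilde h$ is either $h$ or has the form $P^{k_i}S_\zeta h_i$ with $\|h_i\|_\infty\le\|h\|_\infty$. So $\|\tilde h\|_s\lesssim\|h\|_s$, by \eqref{eqn:recover}.
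\end{proof}

The next lemma turns mixing at one fixed scale into contraction at every scale.

\begin{lemma}\label{lem:upgrade}
There exists $\zeta_0>0$, independent of $\ep$, with the following property. Let $\Theta\in\{\Pi,\Pi_0\}$ and $n\ge n_{\zeta_0}$, and suppose that
\begin{equation}\label{eqn:coarse}
\big|\ip{S_{\zeta_0}f}{(P^n-\Theta)S_{\zeta_0}h}\big|\le\zeta_0\qquad\text{whenever }|f|,|h|\le1.
\end{equation}
Then for all $\zeta\le\zeta_0$,
$$\big\|A_{\zeta,n+2n_\zeta}-S_\zeta P^{n_\zeta}\Theta P^{n_\zeta}S_\zeta\big\|_{L^2\to L^2}\le\tfrac18.$$
\end{lemma}
\begin{proof}
Call the difference $E$. With $\tilde f=P^{*n_\zeta}S_\zeta f$ and $\tilde h=P^{n_\zeta}S_\zeta h$, we have $\ip f{Eh}=\ip{\tilde f}{(P^n-\Theta)\tilde h}$. Lemma~\ref{lem:pairing}(a) and \eqref{eqn:recover} give $\|E\|_{L^1\to L^\infty}\lesssim1$.

If $|f|,|h|\le1$, then $\|\tilde f\|_u+\|\tilde h\|_s\lesssim1$. By Lemma~\ref{lem:markov} with $j=1$, we may replace $\tilde f,\tilde h$ by $S_{\zeta_0}\tilde f,S_{\zeta_0}\tilde h$ at a cost $O(\zeta_0^{1/2})$. Thus \eqref{eqn:coarse} gives $\|E\|_{L^\infty\to L^1}\lesssim\zeta_0^{1/2}$. By the Riesz--Thorin theorem, $\|E\|_{L^2\to L^2}\lesssim\zeta_0^{1/4}$, and we choose $\zeta_0$ small.
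\end{proof}

\subsection{Equilibrium within the traps}
By \textbf{(I3)}, $F^0$ is ergodic on each $M_i$. By the spectral theorem, the powers of its lazy operator converge strongly to $\Pi$. By Lemma~\ref{lem:return}(c) and invariance of $\mu$, $P$ converges strongly to that lazy operator as $\ep\to0$. The set $\{S_{\zeta_0}h:|h|\le1\}$ is precompact in $L^2$. Hence \eqref{eqn:coarse} holds for $\Theta=\Pi$, a fixed $n$ and all small $\ep$. With this $n$, set
$$\zeta=\ep^{20},\qquad k_0=n+2n_\zeta,\qquad A=A_{\zeta,k_0},\qquad j_0=\lceil10\log(1/\ep)\rceil,\qquad K=j_0k_0.$$
Then $K\asymp\log^2(1/\ep)$. Since $\mu(H)\lesssim\ep$, the operators $P\Pi-\Pi$ and $\Pi P-\Pi$ have $L^2$ norm $O(\ep^{1/2})$. Lemma~\ref{lem:upgrade} therefore gives
\begin{equation}\label{eqn:gap}
\|A-\Pi\|_{L^2\to L^2}\le\tfrac14.
\end{equation}
Quick returns to the holes are rare, because $H$ is thin in the unstable direction and $FH$ is thin in the stable direction. Indeed, by Corollary~\ref{cor:holes} and Lemma~\ref{lem:pairing}(a),
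\begin{equation}\label{eqn:short}
\sum_{k<3K}\ip{\one_{FH}}{P^k\one_H}\lesssim\sum_{k<3K}\ep^{2/3}\big(\kappa^k\ep^{2/3}+\ep\big)\lesssim\ep^{4/3}.
\end{equation}

\begin{lemma}\label{lem:relax}
If $\Pi f=\Pi h=0$ and $\|f\|_u+\|h\|_s\lesssim1$, then
$$\|A^{j_0}h\|_2\lesssim\ep^5+\sum_{k<K}\ip{\one_{FH}}{P^k|h|},\qquad
\|A^{*j_0}f\|_2\lesssim\ep^5+\sum_{k<K}\ip{|f|}{P^k\one_H}.$$
\end{lemma}
\begin{proof}
We have $|P^*\one_{M_i}-\one_{M_i}|\le\one_{FH}$. So for $k\le K$, telescoping bounds $\|\Pi P^kh\|_2$ by a multiple of the first sum. By Lemma~\ref{lem:markov}, the same bound holds for $\|\Pi A^jh\|_2$, $j\le j_0$, up to $O(\ep^5)$. By \eqref{eqn:gap},
$$\|A^{j+1}h\|_2\le\tfrac14\|A^jh\|_2+\|\Pi A^jh\|_2.$$
Iterating proves the first estimate. The second follows by time reversal.
\end{proof}

\subsection{Exchange between the traps}
\begin{lemma}\label{lem:master}
Let $\|h\|_s\lesssim1$, and let $\bar h_i(k)$ be the average of $P^kh$ over $M_i$. For $k\ge2K$,
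\begin{equation}\label{eqn:master}
\bar h_i(k+1)-\bar h_i(k)=\frac1{\mu(M_i)}\sum_{e:\,e_-=i}w_e\big(\bar h_{e_+}(k)-\bar h_i(k)\big)+O(\ep^{4/3}).
\end{equation}
Consequently, \eqref{eqn:coarse} holds for $\Theta=\Pi_0$ and $n=\lceil\ep^{-9/8}\rceil$.
\end{lemma}
\begin{proof}
If $\|f\|_u\lesssim1$ and $k\ge2K$, Lemmas~\ref{lem:markov} and~\ref{lem:relax} give
\begin{equation}\label{eqn:local}
|\ip{f-\Pi f}{P^kh}|\lesssim\|A^{*j_0}(f-\Pi f)\|_2+\ep^5\lesssim\ep^5+\sum_{l<K}\ip{|f-\Pi f|}{P^l\one_H}.
\end{equation}
The right side is always $O(K\ep)$. For $f=\one_{FH_e}$ we have $|f-\Pi f|\le\one_{FH}+O(\ep)$, so it is $O(\ep^{4/3})$ by \eqref{eqn:short}. Thus
$$\ip{\one_{FH_e}}{P^kh}=2w_e\bar h_{e_+}(k)+O(\ep^{4/3}).$$
Now \eqref{eqn:master} follows from $w_{\bar e}=w_e$ and
$$P^*\one_{M_i}-\one_{M_i}=\frac12\sum_{e_-=i}\one_{FH_e}-\frac12\sum_{e_+=i}\one_{FH_e}.$$

The matrix in \eqref{eqn:master} is self-adjoint for the weights $\mu(M_i)$. By connectedness and \textbf{(P2)}, its eigenvalues on vectors of mean zero are negative and of order $\ep$. The weighted mean of $\bar h(k)$ is exactly conserved. Hence, for some $c>0$,
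$$\|\Pi P^kh-\Pi_0h\|_2\lesssim e^{-c\ep(k-2K)}+\ep^{1/3}.$$
Together with \eqref{eqn:local}, this proves the last claim.
\end{proof}

\begin{corollary}\label{cor:tail}
If $\|f\|_u+\|h\|_s\lesssim1$ and $\Pi_0h=0$, then $|\ip f{P^kh}|\lesssim k^{-4}$ for all $k\ge\ep^{-5/4}$.
\end{corollary}
\begin{proof}
Take $\tilde\zeta=k^{-10}$, $k_1=\lceil\ep^{-9/8}\rceil+2n_{\tilde\zeta}$ and $\tilde A=A_{\tilde\zeta,k_1}$. Lemmas~\ref{lem:master} and~\ref{lem:upgrade} give $\|\tilde A-\Pi_0\|_{L^2\to L^2}\le\frac14$. Also $\|\Pi_0\tilde A^jh\|_2\lesssim j\tilde\zeta^{1/2}$, by Lemma~\ref{lem:markov}. Iterating as in Lemma~\ref{lem:relax}, we find $\|\tilde A^jh\|_2\lesssim4^{-j}+jk^{-5}$.

Let $j=\lfloor k/k_1\rfloor-1$, so that $j\gtrsim k^{1/10}$. Apply Lemma~\ref{lem:markov} with one block of length $k-jk_1$ followed by $j$ blocks of length $k_1$. It gives $|\ip f{P^kh}|\lesssim4^{-j}+k^{-4}\lesssim k^{-4}$.
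\end{proof}

\section{The diffusion coefficient}\label{sec:var}
Fix a unit vector $v$. Let $b(e)=v\cdot\Delta_e+\chi(e_+)-\chi(e_-)$, where $\chi$ is a minimiser in \eqref{eqn:SJ}. Then
\begin{equation}\label{eqn:harmonic}
b(\bar e)=-b(e),\qquad\sum_{e_-=i}w_eb(e)=0\quad(1\le i\le m).
\end{equation}
Comparison with $\chi=0$ shows that $b=O(1)$. Summing $b$ along paths that join a trap to its translates by two basis vectors shows that $\max_e|b(e)|\gtrsim1$. Hence $v\cdot\Sigma_J^\ep v\asymp\ep$. Define
$$\xi=\sum_eb(e)\one_{H_e},\qquad\xi^-=\xi\circ F^{-1}=\sum_eb(e)\one_{FH_e}.$$
By \eqref{eqn:harmonic}, Lemma~\ref{lem:return}(d) and Corollary~\ref{cor:holes},
\begin{equation}\label{eqn:xi}
\Pi\xi=\Pi\xi^-=0,\qquad\|\xi\|_s+\|\xi^-\|_u\lesssim1,\qquad\ip\xi\xi=2\pi|Q|\;v\cdot\Sigma_J^\ep v.
\end{equation}
Put $X_n=\sum_{k<n}\xi\circ F^k$. Up to a bounded error, this is the displacement in the direction $v$ after $n$ returns.

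\begin{proof}[Proof of Theorem~\ref{thrm:main}]
We identify the variance of $X_n$, estimate the correlations, and then sum them.

\begin{step}\label{stp:variance}
For fixed $\ep$, $\ \lim_{n\to\infty}\frac1n\int_MX_n^2\,d\mu=2\pi|Q|\;v\cdot\Sigma^\ep v$.
\end{step}
In this step constants may depend on $\ep$. By Kac's formula, the mean time between returns is $2\pi|Q|/\mu(M)$. Theorem~\ref{thrm:classical} and the ergodic theorem show that, under normalised $\mu$, $X_n/\sqrt n$ converges to a centred normal law with variance $2\pi|Q|\,v\cdot\Sigma^\ep v/\mu(M)$.

It remains to check uniform integrability. Let $\nu_n$ be the number of collisions in $n$ returns. On an unstable curve near $o_e$, the points making at least $k$ collisions at the two discs form a bounded number of intervals, since each further collision selects a subinterval of each. These collisions expand by a factor at least $1+c\ep$, by \eqref{eqn:mirror}. So $\nu_1$ has exponential tails, and $\|\nu_n\|_8\le Cn$. For $\lambda\ge1$, Theorem~\ref{thrm:classical} then gives
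$$\mu(|X_n|>\lambda\sqrt n)\le\mu(\nu_n>\lambda n)+\mu\Big(C+\max_{k\le\lambda n}|q_k-q_0|>\lambda\sqrt n\Big)\le C\lambda^{-4}.$$
Thus $X_n^2/n$ is uniformly integrable.

\begin{step}\label{stp:correlations}
$\sum_{k\ge3K}|\ip{\xi^-}{P^k\xi}|\lesssim\ep^{17/12}$.
\end{step}
By \eqref{eqn:xi}, \eqref{eqn:short} and Lemma~\ref{lem:relax}, both $A^{j_0}\xi$ and $A^{*j_0}\xi^-$ have $L^2$ norm $O(\ep^{4/3})$. For $k\ge3K$, Lemma~\ref{lem:markov} gives
$$|\ip{\xi^-}{P^k\xi}|\le|\ip{A^{*j_0}\xi^-}{A_{\zeta,k-2K}A^{j_0}\xi}|+O(\ep^5)\lesssim\ep^{8/3}.$$
The terms with $k<\ep^{-5/4}$ therefore contribute $O(\ep^{17/12})$. By Corollary~\ref{cor:tail}, the others contribute $O(\ep^3)$.

\begin{step}
We have
\begin{equation}\label{eqn:GK}
2\pi|Q|\;v\cdot(\Sigma^\ep-\Sigma_J^\ep)v=\sum_{k<3K}\ip{\xi^-}{P^k\xi}+O(\ep^{17/12}).
\end{equation}
\end{step}
Let $\omega_0,\omega_1,\dots$ be independent fair $\{0,1\}$-valued variables, and put $Y_n=\sum_{i<n}\omega_i$. Then $X_{Y_n}=\sum_{i<n}\omega_i\,\xi\circ F^{Y_i}$. Expanding the square,
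$$\mathbb E\int_MX_{Y_n}^2\,d\mu=\frac n2\ip\xi\xi+\frac12\sum_{0\le i<j<n}\ip{\xi^-}{P^{j-i-1}\xi}.$$
Divide by $n/2$ and let $n\to\infty$. By Steps~\ref{stp:variance} and~\ref{stp:correlations},
$$2\pi|Q|\;v\cdot\Sigma^\ep v=\ip\xi\xi+\sum_{k\ge0}\ip{\xi^-}{P^k\xi}.$$
With \eqref{eqn:xi} and Step~\ref{stp:correlations}, this is \eqref{eqn:GK}.

\medskip
By \eqref{eqn:short}, the right side of \eqref{eqn:GK} is $O(\ep^{4/3})$. Since $v\cdot\Sigma_J^\ep v\asymp\ep$ uniformly in $v$, the theorem follows.
\end{proof}

\section{Example: The triangular Lorentz gas}\label{sec:example}
Consider unit discs on the triangular lattice of spacing $2+w$, and take $\ep=w$. All our conditions hold, by Remark~\ref{rem:assumptions}. Each trap has area $\frac{\sqrt3}4(2+w)^2-\frac\pi2$. The three displacements from its centre to the neighbouring centres have length $(2+w)/\sqrt3$ and sum to zero. So $\chi=0$ is a minimiser in \eqref{eqn:SJ}, and $\Sigma_J^\ep=2D_{\rm MZ}(w)\,\mathrm{Id}$.

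\begin{proof}[Proof of Theorem~\ref{thrm:MZ}]
The lower bound is a case of Theorem~\ref{thrm:main}. For the upper bound, the binomial theorem gives $\sum_{k<3K}P^k=\sum_{n<3K}c_nU^n$, with $0\le c_n\le2$ and $c_0\ge1$. By \eqref{eqn:GK}, it suffices to prove that, for some $c>0$,
\begin{equation}\label{eqn:two}
\ip{\xi^-}\xi\le-c\,\ep^{4/3}\qquad\text{and}\qquad\sum_{1\le n<3K}\mu(FH\cap F^{-n}H)\lesssim\ep^{3/2}.
\end{equation}

The axis of a gate meets the third disc of each adjacent trap perpendicularly, so $\iota o_e=o_e$. Thus $FH_e=\iota H_{\bar e}$ lies within $O(\ep^{1/3})$ of $o_{\bar e}$, and meets no hole except $H_{\bar e}$. By Lemma~\ref{lem:return}(d), both $FH_e$ and $H_{\bar e}$ contain almost all of a square of side comparable to $\ep^{2/3}$ centred at $o_{\bar e}$. Therefore
$$\ip{\xi^-}\xi=-\sum_eb(e)^2\mu(FH_e\cap H_{\bar e})\le-c\,\ep^{4/3}.$$

For the second estimate, let $H^{\rm free}$ be the set of points that pass through a gate without hitting either of its discs. It lies in boxes like those of Corollary~\ref{cor:holes}, but with $|y|\le\ep$. The indicators of these boxes have $Z^s=O(\ep)$. By Lemma~\ref{lem:pairing}(a), $\mu(\iota\hat H\cap H^{\rm free})\lesssim\ep^{5/3}$.

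The unstable curves that foliate $\iota\hat H$ lie within $\eta=O(\ep^{1/3})$ of the points $o_e$. By Lemma~\ref{lem:onestep}(a), Lemma~\ref{lem:front}(b) and \eqref{eqn:product}, the indicator $f$ of $F(\iota\hat H\setminus H^{\rm free})$ satisfies $Z^u(f)\lesssim\ep^{1/6}\ep^{2/3}=\ep^{5/6}$. Hence, for $n\ge1$,
$$\mu(FH\cap F^{-n}H)\lesssim\ep^{5/3}+\ip f{U^{n-1}\one_{\hat H}}\lesssim\ep^{5/3}+\ep^{5/6}\big(\kappa^n\ep^{2/3}+\ep\big).$$
Summing over $n<3K$ proves \eqref{eqn:two}.
\end{proof}

\end{document}
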